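\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{times}
\usepackage[T1]{fontenc}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\BB{{\mathcal B}}
\def\CC{{\mathcal C}}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\del{\partial}
\def\eps{\varepsilon}
\def\map{\colon}
\def\id{\mathrm{id}}
\def\Step#1){\smallskip\noindent\textbf{#1)}\ }
\renewcommand{\thesubsection}{\Alph{subsection}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{LIOUVILLE MULTIBOOKS\\ A model for the space of contact structures}
\author{Claude}
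\date{Autonomous unpublished manuscript}
\maketitle

These notes turn the correspondence between contact structures and open books
with Liouville pages into a weak homotopy equivalence between spaces. Everywhere
below, $V$ is a closed connected oriented manifold of dimension $2n+1\ge3$, and
$\CC(V)$ is the space of its positive cooriented contact structures. Spaces of
forms and maps carry the $C^\infty$ topology.

Giroux showed in \cite{Gi2} that the contact structures supported by a fixed
Liouville open book form a non-empty and weakly contractible set. The symmetric
assertion is false. Supporting open books exist, by the work of Giroux and Mohsen
\cite{Gi1}, but those of a given contact structure fall into infinitely many
isotopy classes. The best known substitute is a theorem of Breen, Honda and Huang
\cite{BHH} (see also \cite{LV} for $n=1$). Call an open book \emph{strongly
Weinstein} if all its pages are Weinstein domains, with Morse or birth-death
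critical points. Their theorem says that two strongly Weinstein open books
supporting the same contact structure are \emph{stably equivalent}: They are
related by positive stabilizations and destabilizations, conjugations and
Weinstein homotopies.

That result concerns only $\pi_0\CC(V)$, and it cannot extend to Liouville pages.
Indeed, as noted in \cite{BHH}, stabilization preserves the homology of the page
above degree $n$, and for $n\ge2$ there are Liouville domains with such homology
\cite{MNW}. We prove that the symmetric assertion becomes true, with no
hypothesis on the pages, once several open books are allowed to coexist.

Given finitely many maps $h_j=r_je^{i\theta_j}\map V\to\C$ $(j\in A)$, we
consider the \emph{bindings} $K_j:=\{r_j=0\}$, the \emph{tubes}
$N_j:=\{r_j\le1\}$ and the forms $\sigma_j:=r_j\,dr_j\wedge d\theta_j$. For
$I\subset A$, we write $K_I$ and $N_I$ for the intersections, $\sigma_I$ for the
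exterior product and $h_I$ for the map $(h_i)_{i\in I}$. Thus $N_\emptyset=V$ and
$\sigma_\emptyset=1$. For a $1$-form $\beta$, for $m:=n-|I|\ge0$ and for
$j\notin I$, we set
$$ a_I:=\sigma_I\wedge\beta\wedge\frac{(d\beta)^m}{m!},\qquad
   b_{I,j}:=\sigma_I\wedge d\theta_j\wedge\frac{(d\beta)^m}{m!}. $$
We regard these as functions, by means of a fixed positive volume form.

\begin{definition}[Liouville Multibooks]\label{d:mb}
The pair $(\beta,(h_j)_{j\in A})$ is a \emph{(Liouville) multibook} if no $n+1$
tubes have a common point and, whenever $|I|\le n$:
\begin{itemize}
\item $a_I>0$ on $N_I$, provided $I\ne\emptyset$;
\item $b_{I,j}>0$ on $N_I\cap\{r_j\ge1\}$, for every $j\notin I$.
\end{itemize}
It is a \emph{contact multibook} if, in addition, $a_\emptyset>0$, that is,
$\beta$ is a contact form.
\end{definition}

The first axiom says that $h_I\map N_I\to\D^I$ is a fibration with contact
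fibers. The second says that $h_j$ defines an open book with Liouville pages in
$V$ and in each of these fibers. No contact condition is imposed on $V$ itself. A
multibook with one map is a Liouville open book whose pages have been truncated
(Remark \ref{r:dict}), and we simply call it a \emph{Liouville open book}. Large
multiples of the coordinates of $\C^{n+1}$ form a multibook in the standard
sphere.

The axioms are open conditions, and they survive the removal of a map. So we can
let books fade in and out. Let $\Delta^\infty$ be the infinite simplex with vertex
set $\N$ and its weak topology. The \emph{space of multibooks} is
$$ \BB(V)\subset\Omega^1(V)\times C^\infty(V,\C)^{\N}\times\Delta^\infty, $$
the set of triples $(\beta,h,t)$ such that $\beta$ and the maps $h_j$ with $t_j>0$
form a multibook. Let $\BB^c(V)$ be the subspace where $\beta$ is a contact form.

\begin{theorem}[The Space of Contact Structures]\label{t:main}
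The spaces $\BB(V)$ and $\CC(V)$ are weakly homotopy equivalent. More precisely:
\begin{itemize}
\item[\textup{a)}] The inclusion $\BB^c(V)\to\BB(V)$ is a weak homotopy
equivalence.
\item[\textup{b)}] The map $\BB^c(V)\to\CC(V)$, $(\beta,h,t)\mapsto\ker\beta$, is
a locally trivial fibration, and the fiber over every contact structure is
non-empty and weakly contractible.
\end{itemize}
\end{theorem}

Part a) is the multibook version of Giroux's result, and Part b) is its converse.
To our knowledge, no description of the higher homotopy groups of $\CC(V)$ by open
books was known, even for $n=1$. On connected components, the theorem gives a
correspondence valid for all Liouville pages, with a single move. A
\emph{deformation} is a path of Liouville open books. An \emph{exchange} replaces
$(\beta,h_1)$ by $(\beta,h_2)$ when $(\beta,h_1,h_2)$ is a multibook.

\begin{corollary}[Correspondence for Liouville Pages]\label{c:exch}
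Two Liouville open books in $V$ support isotopic contact structures if and only if
they are related by finitely many deformations and exchanges.
\end{corollary}

If stabilizations are allowed as well, two exchanges are enough:

\begin{theorem}[From Liouville to Weinstein]\label{t:wein}
Every Liouville open book can be made strongly Weinstein by deformations and one
exchange. Hence, by \cite{BHH}, two Liouville open books supporting isotopic
contact structures become stably equivalent after deformations and one exchange on
each side.
\end{theorem}

The homological obstruction above shows that this exchange cannot be omitted. We
do not bound the number of exchanges in Corollary \ref{c:exch}. Nor do we answer
the question of \cite{BHH} whether stabilizations suffice for open books with just
one Weinstein page. The last sentence of Theorem \ref{t:wein} is the only place
where \cite{BHH} is used.

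The first part of the paper extends the construction of Thurston--Winkelnkemper
\cite{TW} and Giroux \cite{Gi1,Gi2} to multibooks. It also gives a normal form,
similar in spirit to the regularizations of normal crossing symplectic divisors
in \cite{TMZ}. The second part adds new books to an arbitrary family of
multibooks. These come from Donaldson's approximately holomorphic sections
\cite{Do}, brought to contact geometry in \cite{IMP,Mo,Gi1}. We construct them
from scratch, with the Lov\'asz local lemma in place of Donaldson's induction,
because their bindings must be braided about the old ones. Comparing divisors
through a third one of much higher degree is an idea found in \cite{CM}, and the
use of such coning arguments to prove contractibility is familiar from \cite{GR}.
The exchange is a symplectic relative of the exchangeable braids of Morton
\cite{Mor} and the mutually braided open books of Rudolph \cite{Ru}.

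\subsection{Liouville multibooks on their own}

A \emph{profile} is a smooth non-decreasing function $g\map\R_{\ge0}\to\R_{\ge0}$
which equals $r^2$ near $0$ and is constant on $[1,\infty)$. It is
\emph{$(\eps,C)$-steep} if $g'\ge Cg$ on $[0,1-\eps]$. Given numbers $c_j\ge0$, we
set
$$ \wh\beta:=\beta+\sum_j c_j\,g(r_j)\,d\theta_j,\qquad
   w_j:=c_j\,\frac{g'(r_j)}{r_j},\qquad w_L:=\prod_{j\in L}w_j. $$
Then $d\wh\beta=d\beta+\sum w_j\sigma_j$. Since $\sigma_j\wedge d\theta_j=0$, the
functions attached to $\wh\beta$ are
\begin{equation}\label{e:exp}
 \wh b_{I,j}=\sum_L w_L\,b_{I\cup L,j},\qquad
 \wh a_I=\sum_L w_L\,a_{I\cup L}+\sum_{j\notin I}c_j\,g(r_j)\,\wh b_{I,j}.
\end{equation}
Here $L$ runs over the sets disjoint from $I\cup\{j\}$, respectively from $I$, with
$|I\cup L|\le n$. Note that $w_L$ vanishes outside $N_L$.

We also record the effect of a conformal change. Replacing $\beta$ by
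$e^{-\Psi}\beta$ multiplies $a_I$ by a positive function. If
$\sigma_I\wedge d\Psi=\psi'(r_j)\,\sigma_I\wedge dr_j$, it replaces $b_{I,j}$ by
\begin{equation}\label{e:conf}
 e^{-m\Psi}\Bigl(b_{I,j}+\frac{\psi'(r_j)}{r_j}\,a_{I\cup\{j\}}\Bigr).
\end{equation}

A label $j$ is \emph{sharp} if each $b_{I,j}$ has a positive lower bound on
$N_I-K_j$. A multibook is sharp if all its labels are. In that case, the maps
$h_j$ can be multiplied by arbitrary constants $\ge1$, which shrinks the tubes.

\begin{lemma}[Inflation]\label{l:infl}
Consider a form $\beta$ and maps $h_j$ $(j\in A)$ such that no $n+1$ tubes meet.
Fix $F\subset A$ and $\eps\in(0,1)$, and set
$E(x):=\{j\in F: r_j(x)<1-\eps\}$. Assume that, at every $x\in N_I$ with
$E(x)\subset I$, we have $a_I>0$ if $I\ne\emptyset$, and $b_{I,j}>0$ if
$r_j(x)\ge1-\eps$. Take an $(\eps,C)$-steep profile with $C$ large, and then $c$
large. If $c_j\ge c$ for all $j\in F$, then:
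\begin{itemize}
\item[\textup{a)}] $(\wh\beta,h)$ is a multibook. It is contact if some $c_j$ is at
least $c$, or if $\beta$ is contact and $F$ is empty.
\item[\textup{b)}] A label $j\in F$ is sharp for $\wh\beta$ provided that each
$b_{I,j}$ is bounded, and has a positive lower bound on
$\{x\in N_I-K_j: E(x)\subset I\cup\{j\}\}$.
\end{itemize}
The constants $C$ and $c$ can be chosen uniformly in compact families.
\end{lemma}

By openness, every multibook satisfies the hypothesis with $F=\emptyset$ and $\eps$
small.

\begin{proof}
Let $\gamma>0$ be the minimum of $g'(r)/r$ on $[0,1-\eps]$, and assume
$c\gamma\ge1$. If $G\subset E(x)$ and $L\not\supset G$, then
$w_L\le w_{L\cup G}/(c\gamma)$ at $x$. This gives the following principle. Suppose
that numbers $y_L$ are bounded by a fixed constant, and that $y_L\ge y_0>0$
whenever $L\supset G$ and $w_L\ne0$. Then $\sum w_Ly_L\ge y_0/2$ for large $c$.

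Apply this to the first formula in \eqref{e:exp}, with $G=E(x)-(I\cup\{j\})$. We
get a positive lower bound for $\wh b_{I,j}$ on $N_I\cap\{r_j\ge1-\eps\}$. Under
the hypothesis of b), we get one on $N_I-K_j$.

Now let $C_0$ bound all the functions $r_j|b_{I,j}|$. Where $r_j<1-\eps$,
steepness gives
$c_jg(r_j)|\wh b_{I,j}|\le(C_0/C)\sum_{L\ni j}w_L$. Therefore
$$ \wh a_I\ge a_I+\sum_{L\ne\emptyset}w_L\Bigl(a_{I\cup L}-\frac{|A|C_0}{C}\Bigr)
   +\sum_{j\notin I,\ r_j\ge1-\eps}c_j\,g(r_j)\,\wh b_{I,j}. $$
The last sum is non-negative on $N_I$. Choose $C$ so that $|A|C_0/C$ is at most
half the lower bound for the $a_I$ provided by the hypothesis. The principle, with
$G=E(x)-I$, then shows that $\wh a_I(x)>0$ unless $I$ and $E(x)$ are both empty.
In that remaining case, the same inequality gives
$\wh a_\emptyset\ge a_\emptyset+\gamma'\max_jc_j$ for some $\gamma'>0$. This proves
a).
\end{proof}

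The contact structure \emph{supported} by a multibook is $\ker\wh\beta$, where some
$c_j$ is large. By the lemma, its isotopy class depends neither on the $c_j$ nor on
the profile (steep profiles form a convex set). It is unchanged by deformations and
by the removal of a map.

\begin{remark}[Ideal Pages]\label{r:dict}
Let $(\beta,h)$ be a multibook with one map, $g$ a sufficiently steep profile and
$u:=\sqrt g$. By \eqref{e:conf}, the form $d(\beta/u(r))$ is symplectic on the
fibers of $\theta$. So we have a Liouville open book in the sense of \cite{Gi2},
with defining map $u(r)e^{i\theta}$, and the forms $\wh\beta$ are binding forms.
Its ideal pages are the domains $\{\theta=\mathrm{const},\ r\ge1\}$, extended by
collars in which the Liouville field is transverse to the levels of $r$.

Conversely, take a Liouville open book in the sense of \cite{Gi2}, with defining
map $h$ and a contact binding form $\beta$. Let $\eps$ be small, and let $u(r)$ be
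positive, constant near $0$ and equal to $r$ for $r\ge\eps/2$. Then
$(\beta/u(|h|),h/\eps)$ is a contact multibook. Both passages preserve the open
book and the supported contact structure.
\end{remark}

We now turn to families. Let $Q:=[0,1]^d$, let $Q_1,\dots,Q_\nu$ be compact subsets
of $Q$, and set $A(q):=\{j:q\in Q_j\}$. Consider contact forms $\alpha$ and maps
$h_j$ depending smoothly on $q\in Q$; the parameter is omitted from the notation.
This family is \emph{admissible} if $(\alpha,(h_j)_{j\in A(q)})$ is a multibook for
every $q$. The sets $Q_j$ need not cover $Q$.

By openness, an admissible family remains so when the $Q_j$ are replaced by small
nested compact neighborhoods $Q_j^+\subset Q_j^{++}$. We write $A^+(q)$ and
$A^{++}(q)$ for the corresponding sets of labels. We denote by
$\chi_j,\chi_j^+\map Q\to[0,1]$ smooth functions which equal $1$ on $Q_j$, $Q_j^+$
and are supported in $Q_j^+$, $Q_j^{++}$, respectively. Finally,
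$\zeta\map\R_{\ge0}\to[0,1]$ is a fixed cutoff, equal to $1$ on $[0,\frac12]$ and to
$0$ on $[1,\infty)$.

\begin{definition}[Normal Families]
An admissible family is \emph{normal} if its multibooks are sharp and if, for
$q\in Q_j$, the tube $N_j$ has a product structure $K_j\times\D$, smooth in $q$,
with the following properties. The map $h_j$ is the second projection. The rotation
field $\del_j$ preserves $\alpha$, as well as $h_i$ and $\del_i$ for
$i\in A(q)-\{j\}$. Moreover, $\alpha(\del_j)=r_j^2$.
\end{definition}

\begin{proposition}[Normal Form]\label{p:normal}
Every admissible family can be deformed, through admissible families, to a normal
one.
\end{proposition}

\begin{proof}
We work with the labels in $A^{++}(q)$. Choose $\eps$ so that the axioms hold with
the conditions $r_i\le1$ and $r_j\ge1$ relaxed to $r_i\le1+3\eps$ and
$r_j\ge1-3\eps$.

\Step1) \emph{Retractions.}
We construct product charts $K_I\times\C^I$ near each $K_I$, with last coordinates
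$h_I$, which agree near $K_J$ with the chart of $K_J$ whenever $J\supset I$. We
proceed by decreasing induction on $|I|$. Near the deeper strata, the charts already
built define flat connections for the submersion $h_I$. After shrinking, these agree
on overlaps, since the neighborhoods of $K_J$ and $K_{J'}$ meet only inside the
chart of $K_{J\cup J'}$. Extend them to a connection near $K_I$ by a partition of
unity on $V\times Q$, and use radial parallel transport.

We obtain $\delta_0>0$ and retractions $\pi_j\map\{r_j\le\delta_0\}\to K_j$ such
that $h_i\pi_j=h_i$ and $\pi_i\pi_j=\pi_j\pi_i$ on $\{r_i,r_j\le\delta_0\}$, for
$i\ne j$.

\Step2) \emph{Flattening along the bindings.}
For $\delta\ll\delta_0$ and $u\in[0,1]$, consider the operators
$$ \Pi_j:=\id+u\,\chi_j\,\zeta(r_j/\delta)\,(\pi_j^*-\id), $$
acting on forms and functions. They commute, by Step 1. Set
$$ \beta^u:=\Bigl(\prod_j\Pi_j\Bigr)\alpha,\qquad
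   h_i^u:=\Bigl(\prod_{j\ne i}\Pi_j\Bigr)h_i. $$
The map $h_i^u$ is $C^0$-close to $h_i$ and equals $h_i$ on $\{r_i\le\delta_0\}$.
For $q\in Q_j$, the form $\beta^1$ and the maps $h_i^1$ $(i\ne j)$ are pullbacks by
$\pi_j$ near $K_j$.

Fix a point $x$, and let $I_0:=\{i\in A^+(q):r_i(x)\le\delta\}$. On the fiber of
$h_{I_0}$ through $x$, the cutoffs are constant near $x$. So, on this fiber,
$\beta^u$ and the $h_l^u$ are $O(\delta)$-close to $\alpha$ and the $h_l$ in
$C^1$-norm. If $I\supset I_0$, the functions $a_I$ and $b_{I,j}$ depend only on these
restrictions. Hence, for small $\delta$, the pairs $(\beta^u,h^u)$ satisfy the
hypothesis of Lemma \ref{l:infl} with $F=A^+(q)$. They do so even for
$r_j\ge1-2\eps$.

\Step3) \emph{Sharpening.}
From now on, $r_j$ means $|h_j^1|$. Let $\psi$ be a non-decreasing function, equal to
$C_1r^2$ on $[0,1-2\eps]$ and constant on $[1-\eps,\infty)$. Set
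$\Psi:=\sum\chi_j\psi(r_j)$. If $E(x)\subset I$, then $\sigma_I\wedge d\Psi=0$ at
$x$. So the pairs $(e^{-u\Psi}\beta^1,h^1)$ also satisfy the hypothesis of the
lemma.

Let $q\in Q_j$. Near $K_j$, the form $\sigma_I\wedge(d\beta^1)^m$ is a $2n$-form
pulled back from a manifold of dimension $2n-1$, so it vanishes. Thus the functions
$b_{I,j}$ of $\beta^1$ are bounded. The same holds for
$e^{-\Psi+\psi(r_j)}\beta^1$, and hence for $e^{-\Psi}\beta^1$ by \eqref{e:conf}.
Where $E(x)\subset I\cup\{j\}$, formula \eqref{e:conf} applies to $\Psi$ itself. It
gives a positive lower bound for $b_{I,j}$ on $N_I-K_j$, once $C_1$ is large. So
$e^{-\Psi}\beta^1$ satisfies the hypothesis of Lemma \ref{l:infl}~b).

\Step4) \emph{The deformation.}
Choose a profile and a constant $c\ge1$ which work for all the pairs above, and also
for the original family with $F=\emptyset$. First add $\sum c_jg(r_j)\,d\theta_j$ to
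$\alpha$, with $c_j$ growing from $0$ to $c\chi_j^+$. Then keep the $c_j$ fixed, and
inflate the pairs of Steps 2 and 3 as $u$ runs from $0$ to $1$. By Lemma
\ref{l:infl}, this is a path of admissible families, and its end is sharp.

For $q\in Q_j$, the final form is given near $K_j$ by
$$ e^{-C_1r_j^2}\,\pi_j^*\beta'+\pi_j^*\beta''+c\,r_j^2\,d\theta_j, $$
where $\beta'$ and $\beta''$ are forms on $K_j$. It is invariant under $\del_j$, and
its value on $\del_j$ is $c\,r_j^2$. It remains to multiply all the maps by a large
constant $C_2$, and the form by $C_2^2/c$.
\end{proof}

The normal form lets us speed up the Reeb flow around the bindings. We write
$\mu_j:=r_j^2$.

\begin{lemma}[Spinning]\label{l:spin}
Let $(\alpha,h)$ be a member of a normal family. Let $H$ be a function of the
$\mu_j$ which is independent of $\mu_j$ near $\{\mu_j\ge1\}$. Assume that its
partial derivatives $H_j$ are non-negative and that $H^\flat:=H-\sum\mu_jH_j>0$.
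Then $(\alpha/H,h)$ is a sharp contact multibook, with Reeb field
\begin{equation}\label{e:reeb}
 H^\flat R_\alpha+\sum_jH_j\,\del_j.
\end{equation}
\end{lemma}

\begin{proof}
We have $d\alpha(\del_j,\cdot)=-d\mu_j$ on $N_j$, and hence
$R_\alpha\cdot\mu_j=0$ there. The field $X$ in \eqref{e:reeb} thus satisfies
$\alpha(X)=H$ and $d\alpha(X,\cdot)=-dH$, while $dH(R_\alpha)=0$. This proves
\eqref{e:reeb}.

The same formula holds in each fiber of $h_I\map N_I\to\D^I$, with the sums taken
over $j\notin I$. Now $b_{I,j}/a_I$ is the value of $d\theta_j$ on the Reeb field of
this fiber. Since $d\theta_j(\del_l)$ is $1$ for $l=j$ and $0$ otherwise, this value
keeps a positive lower bound.
\end{proof}

The functions $H$ allowed in the lemma form a convex set containing $1$.

\subsection{Liouville multibooks in contact geometry}

The heart of Theorem \ref{t:main} is the following statement.

\begin{proposition}[Adding Books]\label{p:add}
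Every admissible family can be deformed, through admissible families, to one which
remains admissible after adding finitely many new maps $h_v$, with compact sets
$Q_v$ whose interiors cover $Q$.
\end{proposition}

We call the given labels \emph{old}. By Proposition \ref{p:normal}, we assume that
the family is normal for the sets $Q_j^{++}$, and we denote its contact forms by
$\alpha_0$. Choose compatible complex structures $J$ on $\xi:=\ker\alpha_0$,
smooth in $q$, which are invariant under $\del_j$ on $\{\mu_j\le\frac14\}$ when
$\chi_j^+(q)\ne0$. To obtain them, average a metric under the commuting rotations,
with cutoffs, and take the polar decomposition.

The new bindings will follow the Reeb flow only approximately. To braid them about
the old ones, we need that flow to rotate much faster than it distorts $J$.

\begin{lemma}[Fast Rotation]\label{l:fast}
There are constants $D$ and $L_0$ with the following property. For every
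$\Lambda>0$, there are functions $H\in[\frac12,1]$ as in Lemma \ref{l:spin}, with
$H^\flat\ge\frac12$, such that the Reeb field $R$ of $\alpha:=\alpha_0/H$ satisfies:
\begin{itemize}
\item[\textup{(R1)}] $|\mathcal L_RJ|\le D$, and $R$ has no closed orbit of period
at most $L_0$.
\item[\textup{(R2)}] For $q\in Q_j^+$, we have $|d\theta_j(R)-\Lambda|\le D$ on a
neighborhood $U_j$ of $K_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a small $\mu_*>0$. Choose a non-decreasing function $\psi$ which vanishes on
$[\mu_*,\infty)$, with $\psi'=\Lambda$ near $0$ and $|\mu\psi''(\mu)|\le1$. This is
possible because $\int_0d\mu/\mu$ diverges. Then $\psi'(\mu)\le\log(\mu_*/\mu)$ for
$\mu\le\mu_*$. So $|\psi|$ and $\mu\psi'$ are at most $\mu_*$, and
$\sqrt\mu\,\psi'\le\sqrt{\mu_*}$.

Set $H:=1+\sum\chi_j^+\psi(\mu_j)$. By \eqref{e:reeb}, $R$ is
$O(\sqrt{\mu_*})$-close to $R_{\alpha_0}$, uniformly in $\Lambda$. Using finitely
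many flow boxes for $R_{\alpha_0}$, we see that $R$ has no short closed orbits.
Formula \eqref{e:reeb} also gives (R2), since $d\theta_j(R_{\alpha_0})$ is bounded.

Extend $J$ by $JR_{\alpha_0}=0$. For a function $f$ and a vector field $X$, we have
$\mathcal L_{fX}J=f\mathcal L_XJ+O(|df|\,|X|)$. In \eqref{e:reeb}, both $H^\flat$
and $dH^\flat$ are bounded independently of $\Lambda$. Moreover,
$\mathcal L_{\del_j}J=0$ on the support of $H_j$, and
$|dH_j|\,|\del_j|=O(\mu_j|\psi''(\mu_j)|)=O(1)$.
\end{proof}

Along $K_j$, the rotation acts unitarily on $\xi$, and $d\alpha=2\sigma_j/H$ on the
rotating plane. Hence:
\begin{itemize}
\item[(R3)] For the metric $d\alpha(\cdot,J\cdot)$, the form $dh_j|_\xi$ is complex
linear along $K_j$, with norm in $[\frac12,1]$. The forms $dh_i|_\xi$ and
$dh_j|_\xi$ are orthogonal along $K_i\cap K_j$.
\end{itemize}

We now fix the scales. Let $\rho$ be large, and set $\epsilon:=e^{-\rho}$. The
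letter $P$ stands for various quantities of the form $C\rho^C$, where $C$ depends
only on $n$, $d$ and $\nu$. Thus $P\epsilon$ is as small as we wish. We then choose,
in this order:
\begin{itemize}
\item a time $L>0$ such that $20\rho L<L_0$ and $\rho DL\le\epsilon^2$;
\item the speed $\Lambda:=e^\rho/L$;
\item a very large number $k$; the symbol $o(1)$ refers to $k\to\infty$;
\item very small cubes $Q_v\subset Q_v^+$ in $Q$, the interiors of the $Q_v$
covering $Q$, such that each $Q_v^+$ meets a number of the others bounded in terms
of $d$.
\end{itemize}
The labels $v$ are called \emph{new}, and $A^+(q)$ now includes them. Lengths are
measured in the metric $k\,d\alpha(\cdot,J\cdot)+\alpha^2/L^2$. We set $R':=LR$.

At each point, take a Darboux chart $(z,t)\in\C^n\times\R$ in which
$\alpha=dt+\lambda_0(z)$, where $\lambda_0(z):=\frac12\operatorname{Im}(\bar z\cdot dz)$,
and in which $J$ is standard at the origin. Moser's method provides such charts
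depending continuously on $q$, on the point and on a unitary frame. Extend them
along the Reeb flow, and set $Z:=\sqrt k\,z$ and $T:=t/L$. By (R1), we get embedded
charts $\{|Z|,|T|\le10\rho\}$ in which
$$ k\alpha=kL\,dT+\lambda_0(Z),\qquad R'=\del_T. $$
We identify $\xi$ with $\C^n$ by $dZ$. Again by (R1), $J$ is $\epsilon$-close to the
standard structure in $C^1$-norm, and the metric is $O(\epsilon)$-close to the
Euclidean one.

For an old label $j\in A^+(q)$, set $f_j:=\sqrt k\,h_j$. The Reeb flow preserves
$r_j$ in $N_j$. So, in a chart whose unit ball meets $\{|f_j|\le1\}$, we have
\begin{equation}\label{e:old}
 f_j=e^{i\varphi_j(T)}\,\ell_j(Z)+o(1)\quad\text{in $C^1$-norm},
\end{equation}
where $\varphi_j$ is real and $\ell_j$ is real affine. By (R3), the forms $d\ell_j$
are $O(\epsilon)$-close to pairwise orthogonal complex linear forms with norms in
$[\frac12,1]$.

For a function $f$, we write $\del f$ and $\bar\del f$ for the $J$-linear and
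$J$-antilinear parts of $df|_\xi$. The \emph{modulus} of a linear map is the radius
of the largest ball about $0$ contained in the image of the unit ball.

\begin{lemma}[Transverse Functions]\label{l:trans}
There are a number $\eta=1/P$ and functions $f_v\map V\to\C$, independent of $q$,
with the following properties for every $q\in Q$:
\begin{itemize}
\item[\textup{(T1)}] If $q\in Q_v^+$ then, on the ball of radius $2$ in every chart,
$$ \|e^{-ikLT}f_v\|_{C^2}\le P,\qquad
   \|e^{-ikLT}\,\bar\del f_v\|_{C^1}\le P\epsilon. $$
\item[\textup{(T2)}] If $E\subset A^+(q)$ and $|f_j(x)|\le\eta$ for all $j\in E$,
then $df_E\map\xi_x\to\C^E$ has modulus at least $\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
\Step1) \emph{Random functions.}
For each $v$, fix a parameter in $Q_v$ and a maximal $1$-separated subset of $V$ for
the corresponding metric. In a chart at each point of this set, consider the $n+1$
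peaks
$$ e^{ikLT}\,\zeta(|T|/4)\,\zeta(|Z|/\rho)\,p(Z)\,e^{-|Z|^2/4},\qquad
   p\in\{1,Z_1,\dots,Z_n\}. $$
Let $f_v$ be the linear combination of all these peaks with random coefficients. All
coefficients, for all $v$, are independent and uniformly distributed in the unit
disk.

For a function $s=e^{ikLT}f$, we have
$$ e^{-ikLT}\,ds|_\xi=d_Zf-i\lambda_0f-\frac{\del_Tf}{kL}\,\lambda_0. $$
If $f=p\,e^{-|Z|^2/4}$, the first two terms add up to
$(dp-\frac12p\,\bar Z\cdot dZ)\,e^{-|Z|^2/4}$, which is complex linear. The cutoff in
$Z$ creates an error of at most $Pe^{-\rho^2/16}$. So each peak satisfies the
estimates (T1) throughout its own chart.

A transition between two charts preserves $\alpha$. It therefore has the form
$(Z,T)\mapsto(\phi(Z),T+T_0+\vartheta(Z)/kL)$, with
$d\vartheta=\lambda_0-\phi^*\lambda_0$. Here $|d\phi|\le2$, and the higher
derivatives of $\phi$ are $o(1)$. Hence the estimates hold in the other charts too.
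At most $P$ peaks meet any ball of radius $2$, so (T1) holds for all values of the
coefficients.

Every point $x$ is within distance $1$ of the center of some chart used for $f_v$.
At $x$, the pairs (value, $\del$) of the $n+1$ peaks of that chart form a basis of
$\C^{n+1}$, with determinant bounded below in terms of $n$. Therefore:
\begin{itemize}
\item[(T3)] The random vector $(f_v(x),\del f_v(x))\in\C^{n+1}$ has density at most
$P$.
\end{itemize}
Once $k$ is fixed, all the possible functions $f_v$ form a bounded subset of
$C^\infty(V,\C)$, independent of the size of the cubes. By uniform continuity, (T1)
and (T3) hold for all $q\in Q_v^+$ if the cubes are small.

\Step2) \emph{Bad events.}
Let $\eta\ge\sqrt\epsilon$ be small; in this step and the next, the quantities $P$
do not depend on $\eta$. If $E$ contains only old labels, (T2) follows from
\eqref{e:old}. So consider $E=I\cup S$, with $I$ old and $S\ne\emptyset$ new, such
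that the sets $Q_j^+$ $(j\in E)$ have a common point. Fix such a point $q$, and a
maximal $1$-separated subset of $V$ for its metric. To each point $y$ of this subset
we attach a \emph{bad event}: At some point of the closed unit ball about $y$, all the
$|f_j|$ $(j\in E)$ and the modulus of $df_E|_\xi$ are at most $2\eta$.

We claim that this event has probability at most $P\eta$. We may assume
$m:=n-|I|\ge0$, since otherwise it is empty. By \eqref{e:old}, the part of the ball
where $|f_i|\le2\eta$ for all $i\in I$ is covered by $P\eta^{-(2m+1)}$ balls of
radius $\eta$, centered in that part. Multiplying the components of a map by unit
complex numbers does not change its modulus. So, by (T1) and \eqref{e:old}, the bad
event implies the following at one of the centers $x$: All the $|f_v(x)|$ $(v\in S)$
and the modulus of $\del f_E(x)$ are at most $P\eta$. It suffices to show that this
has probability at most $P\eta^{2m+2}$.

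If $|S|>m$, then by (T3) the conditions on the values alone have probability at most
$P\eta^{2|S|}\le P\eta^{2m+2}$.

Suppose $|S|\le m$. The covectors $\del f_i(x)$ $(i\in I)$ are uniformly independent,
and the others have norm at most $P$. So the smallness of the modulus forces some
$\del f_v(x)$, $v\in S$, to lie within $P\eta$ of the span of the remaining
covectors. This span has complex codimension at least $m-|S|+1$. We condition on the
functions other than $f_v$ and use (T3). The probability is at most
$$ P\,\eta^{2(|S|-1)}\cdot\eta^{2}\cdot\eta^{2(m-|S|+1)}=P\eta^{2m+2}. $$
This proves the claim.

\Step3) \emph{The local lemma.}
A bad event involves only the coefficients of the $f_v$, $v\in S$, at points within
distance $3\rho$ of $y$. So it shares coefficients with at most $P$ other bad events.

The Lov\'asz local lemma \cite[Corollary 5.1.2]{AS} concerns finitely many events,
each of probability at most $p$ and each independent of the family of all the others
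except at most $\Delta$. It says that, if $ep(\Delta+1)\le1$, then with positive
probability none of them occurs. This applies with $\eta=1/P$, which does exceed
$\sqrt\epsilon$. We thus obtain (T2), with $2\eta$, at the chosen parameters. If the
cubes are small, uniform continuity gives (T2) for all $q$.
\end{proof}

The fibers of the $f_j$ spiral around their zero sets. Where two zero sets cross
obliquely, one spiral may run against the pages of the other function. The next lemma
removes this defect. For $j\in A^+(q)$, set
$$ \Lambda_j:=\begin{cases}\Lambda&\text{if $j$ is old,}\\ k&\text{if $j$ is new,}
   \end{cases}\qquad
   M_j:=L\Lambda_j\ge e^\rho,\qquad \nabla f_j:=df_j-i\Lambda_jf_j\,\alpha, $$
and let $\theta_j:=\arg f_j$. By (T1), (R2) and (R3), wherever $|f_j|\le1$ we have
\begin{equation}\label{e:bounds}
 |\nabla f_j|\le P,\qquad|\bar\del f_j|\le P\epsilon.
\end{equation}
For new labels, these bounds hold on all of $V$.

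For $\delta\le\eta$, let $g_\delta$ be a function equal to $r^2/2$ on $[0,\delta/2]$
and constant on $[\delta,\infty)$, with $0\le g_\delta'(r)\le r$.

\begin{lemma}[Straightening]\label{l:straight}
There are constants $c=P$ and $\delta=1/P$ such that, for all $q$ and all
$c_j\in[0,c]$,
$$ \wt\alpha:=k\alpha+\sum_{j\in A^+(q)}c_j\,g_\delta(|f_j|)\,
   (d\theta_j-\Lambda_j\alpha) $$
is a contact form. Together with the maps $M_jf_j$ for which $c_j=c$, it forms a
multibook.
\end{lemma}

\begin{proof}
We choose $c$ below, and then $\delta\le\eta$ so that $|A^+(q)|\,c\,\delta^2\le1$ for
all $q$. Differentiating, we get
$$ \wt\omega:=d\wt\alpha=\kappa\,k\,d\alpha
   +\sum_j\Gamma_j\,\tfrac i2\,\nabla f_j\wedge\overline{\nabla f_j}, $$
where
$$ \kappa:=1-\sum_jc_j\,g_\delta(|f_j|)\,\frac{\Lambda_j}{k}\in[\tfrac12,1],\qquad
   \Gamma_j:=c_j\,\frac{g_\delta'(|f_j|)}{|f_j|}\ge0. $$
Fix a point $x$, and set $E:=\{j\in A^+(q):|f_j(x)|\le\delta\}$. Then $\Gamma_j=0$ for
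$j\notin E$. By (T2), $|E|\le n$, so no $n+1$ tubes meet. Let $I\subset E$ be a set of
labels whose tubes contain $x$, so that $M_i|f_i(x)|\le1$ for $i\in I$.

\Step1) \emph{A taming structure.}
By (T2) and \eqref{e:bounds}, the map $\del f_E$ has a complex linear right inverse
$G$ of norm at most $2/\eta$. The automorphism $B:=\id+G\,\bar\del f_E$ of $\xi_x$ is
$P\epsilon$-close to the identity, and $df_E|_\xi=\del f_E\circ B$. So the forms
$df_j|_\xi$ $(j\in E)$ are complex linear for $J':=B^{-1}JB$, and
\begin{equation}\label{e:tame}
 \wt\omega(u,J'u)\ge\tfrac14|u|^2+\sum_{j\in E}\Gamma_j|df_j(u)|^2
 \quad\text{for all $u\in\xi_x$.}
\end{equation}
In particular, $\wt\omega$ tames $J'$ on the complex subspace
$\xi_I:=\xi_x\cap\ker df_I$. With $m=n-|I|$, this gives
$\sigma_I\wedge\alpha\wedge\wt\omega^m>0$.

\Step2) \emph{The characteristic direction.}
For $i\in I$, we have $|df_i(R')|\le1+P$. By (T2), there is a vector $W\in\xi_x$ such
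that
$$ df_i(R'+W)=0\quad(i\in I),\qquad \nabla f_j(R'+W)=0\quad(j\in E-I). $$
Its norm is at most some $P_1$ of the form $P$, which does not depend on $c$ or
$\delta$. Let $u\in\xi_I$ be the unique vector such that $Y:=R'+W+u$ is
$\wt\omega$-orthogonal to $\xi_I$. For $u'\in\xi_I$, the choice of $W$ gives
$$ \wt\omega(u,u')=-\wt\omega(R'+W,u')=-\kappa\,k\,d\alpha(W,u'). $$
Take $u'=J'u$. The right-hand side is at most $2P_1|u|$, so \eqref{e:tame} yields
\begin{equation}\label{e:u}
 |u|\le8P_1,\qquad \Gamma_j\,|df_j(u)|^2\le16P_1^2.
\end{equation}
We set $c:=17P_1^2$.

The vector $Y$ spans the kernel of $\wt\omega$ on $\ker df_I$, and $\alpha(Y)=L$. So,
for every $1$-form $\vartheta$,
$$ \sigma_I\wedge\vartheta\wedge\wt\omega^m
   =\frac{\vartheta(Y)}{L}\,\sigma_I\wedge\alpha\wedge\wt\omega^m. $$
By Step 1, it remains to check the signs of $\wt\alpha(Y)$ and $d\theta_j(Y)$.

\Step3) \emph{The signs.}
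We have
$$ d\theta_j(Y)=M_j+\operatorname{Im}\bigl(\nabla f_j(Y)/f_j\bigr). $$
By \eqref{e:u}, the difference $\wt\alpha(Y)-kL$ is bounded independently of $k$. So
$\wt\alpha(Y)>0$. This proves the first axiom and, for $I=\emptyset$, the contact
condition.

For the second axiom, let $j\notin I$ satisfy $c_j=c$ and $M_j|f_j(x)|\ge1$. There are
four cases.
\begin{itemize}
\item If $|f_j|\le\delta/2$, then $\Gamma_j=c$. So \eqref{e:u} gives
$|\nabla f_j(Y)|=|df_j(u)|<1\le M_j|f_j|$, and $d\theta_j(Y)>0$.
\item If $|f_j|\ge\delta/2$ and $j$ is new, then $d\theta_j(Y)\ge kL-P>0$.
\item Suppose that $|f_j|\ge\delta/2$, that $j$ is old and that $x\in U_j$. After
shrinking $U_j$ independently of $k$, we have $|df_j|_\xi|\le2$ there, by (R3). So (R2)
gives $d\theta_j(Y)\ge e^\rho-DL-36P_1/\delta>0$.
\item If $j$ is old and $x\notin U_j$, then
$d\theta_j(Y)=L\,d\theta_j(R)+o(1)$. This is positive because $(\alpha,h)$ is sharp.
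\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:add}]
By Proposition \ref{p:normal} and Lemma \ref{l:spin}, we can first deform the family to
$(k\alpha,h)$. We must then reach the form $\wt\alpha$ with $c_j=c\chi_j(q)$ for all
labels, old and new.

We begin with the old labels, keeping $c_v=0$ for the new ones. In this case,
$$ \wt\alpha=k\,\frac{\alpha_0}{H/\kappa}+\sum_jc_j\,g_\delta(|f_j|)\,d\theta_j. $$
Here $\kappa$ is a non-increasing function of each $\mu_j$, and both $1-\kappa$ and
$\mu_j\,\del\kappa/\del\mu_j$ are $O(1/k)$. So $H/\kappa$ is allowed in Lemma
\ref{l:spin}, and we move linearly from $H$ to $H/\kappa$. Next we add the sum
gradually. Since the multibooks are sharp, all the terms in \eqref{e:exp} are
non-negative, and we stay among sharp contact multibooks. Finally, sharpness lets us
rescale each old $h_j$ to $M_jf_j$.

We now raise each new $c_v$ from $0$ to $c\chi_v(q)$. By Lemma \ref{l:straight}, the
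old family stays admissible. At the end, it remains so after adding the maps
$h_v:=M_vf_v$ with the sets $Q_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
A map from a compact space to $\BB(V)$ involves only finitely many non-zero weights,
say $t_1,\dots,t_\nu$. We can replace them by the functions $\max(t_j-1/2\nu,0)$,
normalized to have sum $1$. This is achieved by a homotopy in $\BB(V)$ which keeps
$\beta$ fixed. Afterwards, $t_j$ is supported in a compact set $Q_j$, and the labels
$j$ with $q\in Q_j$ form a multibook for each $q$. We always make this reduction. We
also deform the unused maps $h_j$ linearly to $0$.

a) Consider a map $(Q,\del Q)\to(\BB(V),\BB^c(V))$. Apply Lemma \ref{l:infl} with
$F=\emptyset$ and $c_j=u\,\nu c\,t_j$, for $u\in[0,1]$. Forms which are contact at
$u=0$ remain so. At $u=1$, all forms are contact, because some $t_j$ is at least
$1/\nu$. Hence all relative homotopy groups vanish.

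b) Consider a map $Q\to\CC(V)$ with a lift to $\BB^c(V)$ over $\del Q$. Extend the
contact forms and the maps $h_j$ over $Q$, and approximate them by smooth families.
This gives an admissible family with sets $Q_j\subset\del Q$. The deformation of
Proposition \ref{p:add} is a homotopy of our map and of its partial lift. We give the
new maps $h_v$ unused labels, and we insert them by a linear homotopy while their
weights are zero.

Let $t'$ be a partition of unity subordinate to the interiors of the $Q_v$. It defines
a lift over all of $Q$. The enlarged family is admissible, so the linear homotopy from
$t$ to $t'$ over $\del Q$ stays in $\BB^c(V)$. As this holds for every $d\ge0$, the map
$\BB^c(V)\to\CC(V)$ is a weak homotopy equivalence.

This map is equivariant under the orientation-preserving diffeomorphisms of $V$. By
Gray's theorem, their action on $\CC(V)$ has local sections. So the map is a locally
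trivial fibration, and its fibers are non-empty and weakly contractible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:exch}]
Deformations and exchanges preserve the isotopy class of the supported contact
structure, by Lemma \ref{l:infl}. Conversely, regard two Liouville open books as points
of $\BB(V)$ with $t_1=1$. If they support isotopic contact structures, Theorem
\ref{t:main} joins them by a path. Cut this path into closed intervals on each of which
some weight $t_j$ stays positive, with $j=1$ on the first and last ones. Along each
interval, $(\beta,h_j)$ undergoes a deformation. At each cut where the label changes, we
have an exchange.
\end{proof}

\begin{remark}[Dimension Three]
For $n=1$, the tubes are disjoint, and the axioms read $\sigma_i\wedge\beta>0$,
$d\theta_j\wedge d\beta>0$ and $\sigma_i\wedge d\theta_j>0$. They define a convex open
set of forms $\beta$. After the reduction of weights used above, a partition of unity
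shows that forgetting $\beta$ is a weak homotopy equivalence from $\BB(V)$ to its image.
So $\CC(V)$ has the weak homotopy type of a space of weighted families of open books,
whose bindings are braided about one another.
\end{remark}

We finish with Theorem \ref{t:wein}. As in \cite{Do,Gi1,Gi3}, the Lyapunov function is
$-\log|f_v|$. Since we may deform the Liouville forms, we need no further
transversality.

\begin{proof}[Proof of Theorem \ref{t:wein}]
By Lemma \ref{l:infl}, we may assume that the given book is contact. Apply Proposition
\ref{p:add} with $Q=Q_1$ a point. There is a single new function $s:=f_v$, and one
exchange leads to the book $(\wt\alpha,M_vs)$. We deform this book in two steps.

\Step1) \emph{Widening the tube.}
In the proof of Lemma \ref{l:straight}, for $I=\emptyset$, we have
$|\nabla s(Y)|\le P_2$ for all values of the $c_j$, with $P_2$ of the form $P$. For
$I=\{v\}$, the positivity of $a_I$ requires only that $M_v|s|$ be bounded independently
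of $k$. So we can enlarge the tube to $\{M_v|s|\le2P_2\}$ and then decrease all the
$c_j$ to $0$.

The form is now $k\alpha$. By (T2) and the taming argument in Step 1 of that proof,
$a_{\{v\}}>0$ wherever $|s|\le\eta$. So we can further enlarge the tube to
$\{|s|\le\eta/2\}$.

\Step2) \emph{Changing the Liouville forms.}
By (T1), the pages are locally graphs $T=T(Z)$ in our charts, with first and second
derivatives $o(1)$. Projection along $R$ transfers $J$ and the metric to them. Let
$\lambda$ be the restriction of $k\alpha$ to a page, and set $\phi:=-\log|s|$. On the
page, $\nabla s/s=-d\phi-i\lambda$. So (T1) gives
$$ \|\lambda+d\phi\circ J\|_{C^1}\le P\epsilon. $$
By (T2), we also have $|d\phi|\ge\frac12$ on the page wherever $|s|\le\eta$.

Perturb $\phi$ slightly in $C^2$-norm, inside $\{|s|>\eta\}$, so that its restrictions
to the pages have only Morse and birth-death critical points. This is a generic property
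of one-parameter families of functions. Let $\chi$ be a cutoff function of $|s|$, equal
to $0$ near $\{|s|\le\eta/2\}$ and to $1$ on $\{|s|\ge\eta\}$, with derivative at most
$P$. Set
$$ \lambda_u:=\lambda-u\,\chi\,(\lambda+d\phi\circ J),\qquad u\in[0,1]. $$
We extend the correction to a form on $V$ which vanishes on $R$. Since $d\lambda_u$ is
$P\epsilon$-close to $d\lambda$, it tames $J$. So we get a deformation of Liouville open
books, constant on the tube.

Let $X$ be the Liouville field of $\lambda_1$. Where $|s|\ge\eta$, we have
$\lambda_1=-d\phi\circ J$. There, $|X|$ and $|d\phi|$ are comparable, and
$$ d\phi(X)=\lambda_1(JX)=d\lambda_1(X,JX)\ge\tfrac12|X|^2. $$
Where $|s|\le\eta$, the same computation holds up to an error $P\epsilon|X|$, while
$|X|\ge\frac14$. So $X$ is gradient-like for $\phi$ on every page. By Remark
\ref{r:dict}, the resulting open book is strongly Weinstein.
\end{proof}

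\end{document}
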